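# Embedded special Legendrian surfaces of every genus in $S^5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we construct infinitely many closed embedded special Legendrian surfaces of genus $g$ in $S^5$. Hence every closed orientable surface of positive genus is the link of a special Lagrangian cone in $\mathbb C^3$ with an isolated singularity.

## 1. Introduction

A surface in $S^5$ is *special Legendrian* if the cone over it is special Lagrangian in $\mathbb C^3$ [HL]. Cones over closed embedded surfaces are the models for isolated conical singularities of special Lagrangian 3-folds [J2]. Which genera occur? The following was known.

- In genus 0 the cone is a plane (Yau; see [H]).
- In genus 1 there are many examples [CU, H, J1, CM], including infinitely many embedded ones [H].
- Haskins and Kapouleas [HK] constructed infinitely many *immersed* examples of each odd genus. Their method also gives genus 4. Embeddedness was not established; see the account in [HOP].
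- Heller, Ouyang and Pedit [HOP] recently found the first embedded examples of genus greater than one. These have genus $(d-1)(d-2)/2$ with $d$ sufficiently large.

To my knowledge, no embedded example was known in any other genus, and not even an immersed example was known in genus 2.

**Theorem.** *For every $g\ge 2$ there are closed connected embedded special Legendrian surfaces of genus $g$ in $S^5$ with arbitrarily large area. In particular, infinitely many of them are pairwise non-congruent.*

Together with the known cases $g=0,1$, this gives the special Legendrian analogue of Lawson's theorem on minimal surfaces in $S^3$ [L]. By Hopf projection, every closed orientable surface also admits a minimal Lagrangian immersion into $\mathbb{CP}^2$.

**Method.** Lotay and Pacini [LP] prove that minimal Lagrangians in negative Kähler–Einstein manifolds persist under perturbation. Restricted to exact Lagrangian deformations, the overdetermined minimal Lagrangian system becomes one scalar equation, their *scalar Maslov map*. Its linearisation is a multiple of $\Delta+\lambda$, where $\Delta=\operatorname{div}\nabla$ and $\lambda$ is the Einstein constant. This is invertible if $\lambda<0$.

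Our gluing construction uses a scalar equation of the same kind, with $\lambda=6$, the Einstein constant of $\mathbb{CP}^2$. We show that $g-1$ Clifford tori persist when inserted as beads into a long necklace of spheres. Along the necklace, the Fourier modes $l\ge3$ behave as in the negative case, because $l^2>6$. The remaining modes give finitely many obstructions, which we remove using a conservation law. The necklace is slowly twisted, which lets it close up orientably for any number of beads. An arithmetic choice of the twist makes the surface embedded.

Necklaces of Legendrian spheres and the operator $\Delta+6$ are central to [HK]. The twisted cylinders are Joyce's [J1]. We also borrow three ideas from constant mean curvature surfaces: moving pieces by isometries [K], flux [KKS], and blow-up proofs of weighted estimates [MP].

**Conventions.** A dot denotes the real inner product, and $\alpha=iw\cdot dw$ is the contact form on $S^5$. Put
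$$S^2=S^5\cap\mathbb R^3,\qquad e_1=(1,0,0),\qquad \zeta=e^{2\pi i/3},\qquad r=|(w_2,w_3)|.$$
The *axis* is the circle $r=0$. Vectors in $\mathbb R^3$ are identified with diagonal matrices.

Let $R=\operatorname{diag}(1,1,-1)$. Let $\mathfrak g$ be the 4-dimensional space of traceless Hermitian matrices commuting with $R$, and $\mathfrak p\subset\mathfrak g$ the 3-dimensional subspace of real matrices. Put $h_b(w)=w^*bw$ and $b^0=\operatorname{diag}(2,-1,-1)$. Constants $c,C>0$ may depend on $g$, but not on the parameters $N,\tau,\mu$ below.

## 2. The scalar equation and the flux

Let $X:\Sigma\to S^5$ be an oriented Legendrian immersion, with oriented orthonormal frame $E_1,E_2$. Its angle $\theta$ is defined by $\det(X,E_1,E_2)=e^{i\theta}$, and $X$ is special when $\theta=0$. Write the second fundamental form as $iA$, with $A$ tangent-valued.

For a function $f$ and a tangent field $U$, put
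$$X_f=e^{2if}\,\frac{X+iU}{\sqrt{1+|U|^2}}.\tag{1}$$
The derivative of $X+iU$ along a tangent vector $E$ is $E-A(U,E)+i\nabla_EU-i(U\cdot E)X$. Hence $X_f$ is Legendrian exactly when
$$(1+|U|^2)\nabla f=U-\tfrac12A(U,U).\tag{2}$$
If $|\nabla f|(1+|A|)$ is small, this pointwise equation has a unique small solution $U$. We then call $X_f$ the *graph* of $f$. Computing the determinant in the unitary frame $(X,E_1,E_2)$ gives its angle:
$$\theta_f=\theta+6f+\arg\det\big(I-A(U,\cdot)-U\otimes U+i\nabla U\big).\tag{3}$$
This is the scalar Maslov map in our setting.

Formula (1) parametrises a tubular neighbourhood, so every Legendrian $C^1$-close to $X$ is a reparametrised graph. By (3), a Legendrian variation of a special $X$ with $\alpha(\dot X)=2\kappa$ satisfies
$$\dot\theta=(\Delta+6)\kappa.\tag{4}$$
In particular, $(\Delta+6)h_b=0$ on special surfaces, for all $b\in\mathfrak g$. Also, any variation of $f$ in (1) satisfies $\alpha(\dot X_f)=2\dot f$, even at $f\ne0$.

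For $b\in\mathfrak g$ define the 1-form $\varphi_b=\operatorname{Re}\det(w,ibw,dw)$. Since $\operatorname{tr}b=0$, we have $d\varphi_b(E_1,E_2)=-3\operatorname{Re}\det(ibX,E_1,E_2)$. So on any Legendrian surface
$$d\varphi_b=3h_b\sin\theta\;d\mathrm{vol}.\tag{5}$$
The *flux* through a loop $\gamma$ is the linear form $b\mapsto\int_\gamma\varphi_b$ on $\mathfrak g$.

## 3. The building blocks

### 3.1. The Clifford torus

Let $T=\{|z_1|=|z_2|=|z_3|=3^{-1/2},\ z_1z_2z_3>0\}$, viewed in the unitary coordinates
$$w=\Big(\frac{z_1+z_2+z_3}{\sqrt3},\ \frac{z_1+z_2-2z_3}{i\sqrt6},\ \frac{z_1-z_2}{i\sqrt2}\Big).$$
Taking $\sqrt3\,z=(e^{i(\phi+v)},e^{i(\phi-v)},e^{-2i\phi})$ gives
$$w=\Big(\tfrac13(2e^{i\phi}\cos v+e^{-2i\phi}),\ \tfrac{\sqrt2}{3i}(e^{i\phi}\cos v-e^{-2i\phi}),\ \sqrt{\tfrac23}\,e^{i\phi}\sin v\Big).\tag{6}$$
The torus is an orbit of a subgroup of $SU(3)$ and is tangent to $S^2$ at $e_1$, so it is special Legendrian. It is invariant under multiplication by $\zeta$, and meets the axis at $e_1,\zeta e_1,\zeta^2e_1$. The group $\mathfrak S_3$ permuting the $z_j$ is generated by $R$ and the rotation of $(w_2,w_3)$ through $2\pi/3$.

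**Lemma 1.**

(a) *On $T$ near $e_1$ we have $|\operatorname{Im}w|\asymp r^2$.*

(b) *The $R$-invariant kernel of $\Delta_T+6$ is $\{h_b:b\in\mathfrak p\}$, and the $\mathfrak S_3$-invariant kernel is $\mathbb Rh_{b^0}$. If $b\in\mathfrak p$ and $h_b|_T=o(r^2)$ at an axis point, then $b=0$.*

(c) *Let $w\in T$ satisfy $\big|1-3|w_3|^2\big|\le1/6$. Then $w_1w_2w_3\notin\mathbb R$. If moreover $Dw\in T$ for a diagonal $D\in SU(3)$, then $D$ is scalar.*

*Proof.* (a) The quadratic parts of $\operatorname{Im}w_2$ and $\operatorname{Im}w_3$ are nonzero multiples of $3\phi^2-v^2$ and $\phi v$.

(b) The character $z_1^{n_1}z_2^{n_2}z_3^{n_3}$ has eigenvalue $\sum_{i<j}(n_i-n_j)^2$ for $-\Delta_T$. So the kernel is spanned by the six functions $z_i\bar z_j$, $i\ne j$. The group $\mathfrak S_3$ permutes them simply transitively, so the two invariant kernels have dimensions 3 and 1.

Near $e_1$, put $x=\operatorname{Re}w$. By (a), $|x|=1+O(r^4)$ and $h_b=x^Tbx+O(r^4)$. A quadratic form is determined by its 2-jet along $S^2$ at $e_1$. Since $h_b(\zeta w)=h_b(w)$, this proves the last claim. The first two follow by counting dimensions.

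(c) The hypothesis says $|\cos2v|\le1/6$. Replacing $(\phi,v)$ by $(\phi+\pi,v+\pi)$ if necessary, we may assume $\cos v>1/2$. From (6),
$$9|w_1|^2=4\cos^2v+1+4\cos v\cos3\phi,$$
$$w_1w_2w_3=\tfrac{2}{9\sqrt3}\sin v\,\big[(2\cos^2v+1)\sin3\phi+i(\cos v-\cos2v\cos3\phi)\big].$$
The imaginary part is nonzero. The four $D$-invariant quantities $|w_3|$, $|w_1|$, $\operatorname{Im}(w_1w_2w_3)$, $\operatorname{Re}(w_1w_2w_3)$ determine in turn $\cos v$, $\cos3\phi$, $\sin v$, $\sin3\phi$. Thus $Dw=\zeta^lw$ for some $l$. No coordinate of $w$ vanishes, so $D=\zeta^l$. ∎

### 3.2. Twisted necklaces

Following [J1], consider the system
$$\dot\omega_1=\overline{\omega_2\omega_3},\qquad\dot\omega_2=-\overline{\omega_1\omega_3},\qquad\dot\omega_3=-\overline{\omega_1\omega_2},$$
with $\omega(0)=(i\epsilon,\sqrt{1-\epsilon^2+\mu},\sqrt{1-\epsilon^2-\mu})$. The quantity $\tau=\operatorname{Im}(\omega_1\omega_2\omega_3)$ is conserved, and $(\tau,\mu)$ are smooth coordinates on the parameters near $0$. We have
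$$|\omega_1|^2=1-y,\qquad|\omega_2|^2=y+\mu,\qquad|\omega_3|^2=y-\mu,$$
where $y(t)$ is even and
$$\dot y^2=4\big[(1-y)(y^2-\mu^2)-\tau^2\big],\qquad\ddot y=4y-6y^2+2\mu^2.\tag{7}$$
For $s\in\mathbb R/2\pi\mathbb Z$ put
$$X(t,s)=\nu^{-1}(\omega_1,\ \omega_2\cos s,\ \omega_3\sin s),\qquad\nu=\sqrt{1+\mu\cos2s}.$$
From now on $X$ denotes this cylinder. Direct differentiation shows that it is special Legendrian for the orientation $(\partial_s,\partial_t)$. Its metric is
$$\Lambda\,(dt^2+\nu^{-2}ds^2),\qquad\Lambda=y-\mu\cos2s-\mu^2\nu^{-2}\sin^22s,$$
and its cubic form $A(\cdot,\cdot)\cdot(\cdot)$ is $\tau(3\nu^{-2}dt\,ds^2-dt^3)$. The flux through any circle $t=\text{const}$ is $b\mapsto\operatorname{tr}(Fb)$, where
$$F=\tau\int_0^{2\pi}\operatorname{diag}(1,-\cos^2s,-\sin^2s)\,\nu^{-3}ds.\tag{8}$$
The reflection $R$ acts by $s\mapsto-s$. For $\tau=\mu=0$ we get $\omega^0=(\tanh t,\operatorname{sech}t,\operatorname{sech}t)$, $y_0=\operatorname{sech}^2t$, and a parametrisation $X^0$ of $S^2\setminus\{\pm e_1\}$.

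**Lemma 2.** *Let $\tau>0$ be small and $|\mu|\le\tau^{7/4}$.*

(a) *The function $y$ has period $P=\log(1/\tau)+O(1)$. Its maxima, at the "equators" $t\in P\mathbb Z$, equal $1-O(\tau^2)$. Its minima, at the "waists" $t\in P(\mathbb Z+\frac12)$, equal $\tau(1+o(1))$. Moreover*
$$y\ge\max(\tau,ce^{-2|t|}),\qquad|\partial_t^jy|\le C_jy,\qquad|\partial_t^j(y-y_0)|\le C_j\min(1,\tau^2e^{2|t|}).$$

(b) *For $1\le|t|\le P/2$ and $\sigma=\operatorname{sign}t$,*
$$y\asymp e^{-2|t|},\qquad\arg(\sigma\omega_1)=-\tau t+O(\tau),\qquad|\omega-\omega^0|+|\dot\omega-\dot\omega^0|\le C\tau e^{|t|}.$$

(c) *We have $\omega(t+P)=e^{i\beta}\omega(t)$, where $\beta\in\mathbb R^3$ is continuous in $(\tau,\mu)$, has zero sum, and satisfies $\beta_1=-\pi-\tau P+O(\tau)$. The difference $\beta_3-\beta_2$ has the sign of $\mu$ and modulus at least $c|\mu|/\tau$.*

*Proof.* The cubic in (7) has roots $1-O(\tau^2)$ and $\pm\tau(1+o(1))$. Integrating $dy/|\dot y|$ and $y\,dy/|\dot y|$ between the positive roots gives the period and the bound $\int_0^Py\,dt\le C$. Equation (7) also gives $y\ge\tau$ and $|\dot y|\le2y$. The first two inequalities of (a) follow.

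The difference $z=y-y_0$ satisfies
$$\ddot z=4z-6(y+y_0)z+2\mu^2,\qquad z(0)=O(\tau^2),\quad\dot z(0)=0.$$
Gronwall's inequality for $2|z|+|\dot z|$ gives the third inequality when $|t|\le\log(1/\tau)$. For larger $|t|$ it is trivial.

The arguments of $\omega_1,\omega_2,\omega_3$ have derivatives
$$-\frac{\tau}{1-y},\qquad\frac{\tau}{y+\mu},\qquad\frac{\tau}{y-\mu}.$$
Their sum stays in $(0,\pi)$. It equals $O(\tau)$ at $t=1$ and $\pi+O(\tau)$ at $t=-1$, so the same two values hold for $\arg\omega_1$. For $1\le|t|\le P/2$, part (a) gives $y\asymp e^{-2|t|}$. Hence $(1-y)^{-1}=1+O(y)$ and $\arg\omega_{2},\arg\omega_3=O(\tau e^{2|t|})$ there. This proves (b) and the formula for $\beta_1$.

Finally, $\beta_3-\beta_2=2\mu\tau\int_0^P(y^2-\mu^2)^{-1}dt$, and $y\le C\tau$ on a unit interval around the waist. ∎

We now write (3) on the cylinder. Let $Jf$ denote the collection of first and second coordinate derivatives of $f$, and put
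$$\mathbf c=(y,\ \dot y/y,\ \tau/y,\ \mu/y,\ s).$$
This vector ranges over a fixed compact set. The metric divided by $y$, the cubic form divided by $y$, and their coordinate derivatives are smooth functions of $\mathbf c$. By (2), the coordinate components of $U$ are therefore smooth functions of $(\mathbf c,\partial f/y)$. So (3) becomes
$$\Lambda\theta_f=f_{tt}+\nu(\nu f_s)_s+6\Lambda f+y\,Q(\mathbf c,Jf/y).\tag{9}$$
Here $Q(\mathbf c,p)$ is a fixed smooth function, defined for $p$ in a fixed ball, and $Q=O(|p|^2)$. It is independent of $s$ when the entry $\mu/y$ is zero. We write $Q'$ for its $p$-derivative, and $\mathbf c_0$ for the value of $\mathbf c$ when $\tau=\mu=0$.

## 4. The model configuration

Fix $m=g-1\ge1$ and put
$$k=m+9,\qquad V=-\tfrac\pi6(2k,\ 2k-3,\ 3-4k),\qquad\beta^0=(-\pi,\tfrac\pi2,\tfrac\pi2),$$
$$B=e^{i\beta^0}=\operatorname{diag}(-1,i,i),\qquad Z=\operatorname{diag}(-\zeta,-\zeta,\zeta).$$
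Then $Z_{11}=e^{-i\pi/3}$, $Z^2=\zeta^2I$, and
$$e^{iV}=Z^mB^{-1}.\tag{10}$$
Let $\Gamma\subset SU(3)$ be the finite group generated by $B$ and $Z$.

**Lemma 3.**

(a) *There is a finite set $\mathcal B\subset\mathbb R/\mathbb Z$ such that $\operatorname{dist}(Ge^{ixV}S^2,T)\ge c\operatorname{dist}(x,\mathcal B)$ for all $G\in\Gamma$ and $x\in\mathbb R$.*

(b) *For all but countably many $x$, we have $Ge^{ixV}T\cap T=\emptyset$ for every $G\in\Gamma$.*

*Proof.* Let $\Sigma$ be $GS^2$ or $GT$, and suppose $|h_V|>c>0$ on $e^{ix_0V}\Sigma\cap T$. We claim that
$$\operatorname{dist}(e^{ixV}\Sigma,T)\ge c|x-x_0|\quad\text{for $x$ near $x_0$.}$$
Otherwise, the curve selection lemma for semianalytic sets gives an analytic arc $(x,p,p')$ in $\mathbb R\times\Sigma\times T$, starting at $x=x_0$, along which $z=e^{ixV}p-p'$ satisfies $|z|<c|x-x_0|$ after the initial point. Comparing leading Taylor terms gives $|\dot z|\le(c+o(1))|\dot x|$ and $|z|=o(|\dot x|)$. Both surfaces are Legendrian, so $\alpha$ takes the values $h_V\dot x$ and $0$ on the velocities of $e^{ixV}p$ and $p'$. These values differ by at most $|\dot z|+C|z|$. Thus $|h_V|\le c$ at the initial point, a contradiction.

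Now
$$h_V=-\tfrac{\pi k}3(1-3|w_3|^2)+\tfrac\pi2(|w_2|^2-|w_3|^2),$$
and $k\ge10$. So Lemma 1(c) applies at every zero of $h_V$ on $T$.

On $Ge^{ixV}S^2$ the product $w_1w_2w_3$ is real. Hence for $\Sigma=GS^2$ the claim applies at every $x_0$. Since $e^{iV}\in\Gamma$, compactness gives (a).

For $\Sigma=GT$ the claim applies unless $Ge^{ix_0V}$ is scalar, which happens for only countably many $x_0$. Every other parameter with an intersection is therefore isolated. This gives (b). ∎

Choose $0=x_0<\dots<x_{m-1}$ with $|x_j-j/m|<1/(8m)$, so that no difference of distinct $x_j$ is exceptional in Lemma 3(b). Call a positive integer $N$ *admissible* if
$$N\equiv1\pmod{4k(2k-3)(4k-3)},\qquad\|Nx\|\ge\tfrac12\|x\|\ \text{ for all }x\in\mathcal B,$$
where $\|\cdot\|$ is the distance to $\mathbb Z$. Dirichlet's simultaneous approximation theorem lets us make all $\|(N-1)x\|$ small within the congruence class. So infinitely many $N$ are admissible. From now on $N$ is admissible and large.

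Put $n_j=\lfloor Nx_j\rfloor$, extended by $n_{j+m}=n_j+N$. Define
$$D_n=Z^{-j}B^ne^{inV/N}\qquad(n_j\le n<n_{j+1}).$$
Let $\Sigma_n=D_nT$ if $n$ is one of the $n_j$, and $\Sigma_n=D_nS^2$ otherwise. By (10), $D_{n+N}=D_n$.

**Lemma 4.** *If $n\not\equiv n'\pmod N$, then $\operatorname{dist}(\Sigma_n,\Sigma_{n'})\ge c/N$.*

*Proof.* The integers $2k$, $2k-3$, $4k-3$ are coprime to $N$. So each diagonal entry of $D_n^{-1}D_{n'}$ is a $12N$-th root of unity whose twelfth power is not $1$. Its imaginary part has modulus at least $c/N$. This settles the case of two spheres.

For a sphere and a torus, apply Lemma 3(a) with $x=(n-n')/N$. This has distance at least $1/N$ from $\mathbb Z$, and at least $\|x'\|/(2N)$ from each nonzero $x'\in\mathcal B$.

Two tori stay a fixed distance apart, by the choice of the $x_j$. ∎

## 5. Solving the equation up to finitely many obstructions

Let $(\tau,\mu)$, with $\tau$ small, range over the topological rectangle
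$$\Pi_N=\big\{\tfrac12|V_1|\le N\tau\log(1/\tau)\le2|V_1|,\quad|\mu|\le\tau^{7/4}\big\}.$$
On $\Pi_N$ we have $NP\asymp1/\tau$, and $N\tau\to0$ as $N\to\infty$.

### 5.1. One bead

Call $e_1$, $\zeta e_1=Z(-e_1)$ and $\zeta^2e_1$ the *exit*, *entry* and *free* points of $T$. Near the exit, $T$ is a graph over $X^0$, with $t\gg0$. Near the entry it is a graph over $ZX^0$, with $t\ll0$. By tangency, both graph functions are $O(e^{-3|t|})$, together with all their derivatives.

Fix a large $t_0$, and cut these functions off over $t_0-3\le|t|\le t_0-2$. This gives an $\mathfrak S_3$-invariant Legendrian torus $T'$ which coincides with the two spheres for $|t|\ge t_0-2$. After dilation by $e^{t_0}$ about either point, $T$ and $T'$ converge smoothly to the same plane as $t_0\to\infty$. So for large $t_0$, the torus $T$ is the graph over $T'$ of an $\mathfrak S_3$-invariant function $u$. For $|t|\ge t_0-2$ this is the original graph function. We identify $T'$ with $T$ by this graph.

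The *core* is $T'\setminus\{|t|>t_0\}$, where the removed discs include the entry and exit points.

For small $(\tau,\mu)$ and small $a\in\mathfrak p$, define a Legendrian immersion $Y^{\tau,\mu,a}$ of the twice-punctured $T'$ as follows.

- It equals $e^{ia}X$ for $t\ge t_0-\frac12$, and $ZX$ for $t\le-t_0+\frac12$.
- It is the inclusion of $T'$ outside $\{|t|>t_0-1\}$.
- On each remaining annulus, write the cylinder as a graph over the sphere, composed with a reparametrisation near the identity. Cut off both the graph function and the reparametrisation, using a function of $t$.

On the core this family is smooth in $(\tau,\mu,a)$, and $Y^{0,0,0}=T'$. It is $R$-equivariant. It is $\mathfrak S_3$-equivariant when $\mu=0$ and $a\in\mathbb Rb^0$.

By Section 2, at $\tau=\mu=0$ the derivative of the angle of $(Y^{0,0,a})_{u+f}$ at $(f,a)=0$ is
$$(\Delta_T+6)(f+\kappa_a).\tag{11}$$
Here $\kappa_a$ is smooth and linear in $a$. It equals $h_a/2$ for $t\ge t_0-\frac12$, and vanishes for $t\le -t_0+\frac12$. The function $\kappa_{b^0}$ is $\mathfrak S_3$-invariant.

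Fix a nonzero smooth $\mathfrak S_3$-invariant function $\eta\ge0$, supported in the interior of the core. For $\lambda\in\mathfrak p$ put $\psi_\lambda=\eta\,h_\lambda|_T$.

### 5.2. The closed surface

From $(\mathbb R/NP\mathbb Z)\times S^1$ remove the $m$ annuli $|t-n_jP|<t_0$, and insert a core in place of each. Call the resulting closed connected surface $M$. It consists of $m$ cores and $m$ *tubes*.

Let $\rho=\min_j|t-n_jP|$ on the tubes, and $\rho=t_0$ on the cores. The *midcircle* $\gamma_j$ of the $j$-th tube is at $t=(n_j+n_{j+1})P/2$. It is an equator or a waist, and on it $\rho=\ell_j\ge c/\tau$.

The midcircles cut $M$ into $m$ *blocks*. Given $a=(a_j)\in\mathfrak p^m$, immerse the $j$-th block by $Y^{\tau,\mu,a_j}$, with $t-n_jP$ in place of $t$. Transplant $u$, $y_0$ and $\mathbf c_0$ in the same way. Cut $u$ off over $\ell_j-2\le\rho\le\ell_j-1$, so that it vanishes near $\gamma_j$.

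Near a midcircle, the two adjacent immersions differ by an element of $SU(3)$. So the orientation with angle near zero is globally defined, and so is the function $\theta_{u+f}$. Thus $M$ is orientable, of genus $m+1=g$.

Extend $\Lambda$ from $\{|t-n_jP|\ge t_0-\frac12\}$ to a positive function on the cores. Choose it smooth in $(\tau,\mu)$, $R$-invariant, and $\mathfrak S_3$-invariant when $\mu=0$. Give $M$ the metric $dt^2+ds^2$ on the tubes, extended by a fixed invariant metric on the cores. **All functions on $M$ are taken $R$-invariant.**

### 5.3. Conditions on the midcircles

Let $\mathcal C_jf\in\mathbb R^6$ consist of the integrals
$$\int_{\gamma_j}f\cos(ls)\,\nu^{-3}ds,\qquad\int_{\gamma_j}f_t\cos(ls)\,\nu^{-3}ds\qquad(l=0,1,2).$$
Define $\mathcal C_j^0$ in the same way, without the factor $\nu^{-3}$.

Let $\Phi_j(f)\in\mathfrak g^*$ be the flux of $X_f$ through $\gamma_j$ minus that of $X$. Cutting $f$ off away from $\gamma_j$, and using (4), (5) and Green's formula, we get
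$$(\Phi_j'(0)f)(b)=\pm3\int_{\gamma_j}(h_bf_t-f\,\partial_th_b)\,\nu^{-1}ds.$$
The function $\nu^2h_b$ is a combination of $1,\cos s,\cos2s$. Hence $\Phi_j'(0)=H_j\mathcal C_j$ for a linear map $H_j:\mathbb R^6\to\mathfrak g^*$.

The map $H_j$ is onto, and its least-norm right inverse $H_j^{-1}$ has norm $O(1/\tau)$. Indeed, its transpose contains two $2\times2$ diagonal blocks with bounded entries and determinants of modulus at least $c\tau$:

- For diagonal $b$, put $b'=(b_2-b_3)/2$. The coefficients of $1$ and $\cos2s$ in $\nu^2h_b$ are $(1-\frac32y)b_1+\mu b'$ and $-\frac\mu2b_1+yb'$. The determinant is $\ddot y/4$, which has modulus at least $c\tau$ at equators and waists.
- For off-diagonal $b$, we have $\nu^2h_b=2\operatorname{Re}(b_{12}z)\cos s$ with $z=\bar\omega_1\omega_2$. Here $\operatorname{Im}(\bar z\dot z)=\tau(1+\mu)$.

Define
$$\mathcal G_j(f)=\mathcal C_jf+H_j^{-1}\big(\Phi_j(f)-H_j\mathcal C_jf\big).$$
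Then $H_j\mathcal G_j=\Phi_j$. So the condition $\mathcal G_j(f)=0$ keeps the flux exactly equal to that of $X$.

For $\xi=(f,a,\lambda)\in C^{2,1/2}(M)\times\mathfrak p^m\times\mathfrak p^m$, put
$$\mathcal F(\xi)=\Big(\Lambda(\theta_{u+f}-\psi_\lambda),\ (\mathcal G_j(f))_j\Big)\in C^{0,1/2}(M)\times\mathbb R^{6m},$$
where $\psi_\lambda=\psi_{\lambda_j}$ on the $j$-th core. We use the norms
$$\|\xi\|_\delta=\sup_pe^{\delta\rho(p)}\|f\|_{C^{2,1/2}(B_1(p))}+|a|+|\lambda|,$$
$$\|(E,(v_j))\|_\delta=\sup_pe^{\delta\rho(p)}\|E\|_{C^{0,1/2}(B_1(p))}+\max_je^{\delta\ell_j}|v_j|.$$
On the tubes $y\ge ce^{-2\rho}$, so $|J(u+f)|/y\le C(e^{-t_0}+\|\xi\|_{9/4})$. Hence, for $t_0$ fixed large enough, $\mathcal F$ is defined and smooth on a $\|\cdot\|_{9/4}$-ball whose radius is independent of $N$.

### 5.4. The linear problem

Define $\mathcal L\xi=(L\xi,(\mathcal C_j^0f)_j)$ as follows. On the tubes,
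$$L\xi=f_{tt}+f_{ss}+6yf+Q'(\mathbf c_0,Ju/y_0)Jf.$$
The coefficients in the last term are $O(e^{-\rho})$. On the $j$-th core,
$$L\xi=\Lambda|_{\tau=\mu=0}\big[(\Delta_T+6)(f+\kappa_{a_j})-\psi_{\lambda_j}\big]+6\chi\,(y-y_0)f,$$
where $\chi(t)$ is a cutoff supported near the boundary of the core and equal to $1$ close to it. The two definitions match by (9) and (11).

Call an element of the domain or target *symmetric* if:

- its function is $\mathfrak S_3$-invariant on each block;
- all $a_j$ and $\lambda_j$ lie in $\mathbb Rb^0$;
- the components with $l=1,2$ in each $\mathbb R^6$ vanish.

The operator $\mathcal L$ preserves symmetric elements.

**Lemma 5.** *For large $N$, the operator $\mathcal L$ is invertible and $\|\xi\|_{9/4}\le C\|\mathcal L\xi\|_{9/4}$. If $\mathcal L\xi$ is symmetric, then so is $\xi$, and $\|\xi\|_2\le C\|\mathcal L\xi\|_2$.*

*Proof.* We treat together the full space with $\delta=9/4$ and the symmetric subspace with $\delta=2$.

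In both cases $\mathcal L$ has index zero. The operator on $f$ deforms linearly to the Laplacian of $M$ through elliptic operators preserving the space. The number of extra unknowns equals the number of extra conditions, namely $6m$ or $2m$. It therefore suffices to prove the estimates.

Suppose they fail. By Schauder estimates there is a sequence with $N\to\infty$ such that
$$\sup e^{\delta\rho}|f|+|a|+|\lambda|=1,\qquad\|\mathcal L\xi\|_\delta\to0.$$
We pass to subsequences freely.

*The limit on a bead.* On each block we obtain a solution of $(\Delta_T+6)(f+\kappa_a)=\psi_\lambda$ on the twice-punctured torus, with $f=O(r^\delta)$ at the punctures. These singularities are removable. Pairing with $h_\lambda$ gives $\int\eta h_\lambda^2=0$. By analyticity and Lemma 1(b), $\lambda=0$.

Hence $f+\kappa_a=h_b$, with $b\in\mathfrak p$ in the first case and $b\in\mathbb Rb^0$ in the second. At the entry point $h_b=O(r^\delta)$, which forces $b=0$. This follows from Lemma 1(b) in the first case, and from $h_{b^0}\ne0$ on the axis in the second. At the exit point $h_a=-2f=O(r^\delta)$, so likewise $a=0$. Thus $f=0$.

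*The limit on a tube.* It follows that $\sup e^{\delta\rho}|f|\to1$, and that the supremum is attained at points where $\rho\to\infty$. Translate these points to $t=0$ and normalise $f$ there. The limit is a nonzero solution, even in $s$, of
$$f_{tt}+f_{ss}+6y_\infty f=0\quad\text{on }\mathbb R\times S^1.$$
By (7), $y_\infty$ is zero or a translate of $\operatorname{sech}^2t$. According to whether the points stay at bounded distance from a midcircle, one of the following holds:

1. $|f|\le Ce^{\delta|t|}$, and the modes $l\le2$ have zero Cauchy data on some circle;
2. $|f|\le Ce^{\delta t}$ everywhere, or $|f|\le Ce^{-\delta t}$ everywhere.

The Fourier coefficients satisfy $\ddot f_l=(l^2-6y_\infty)f_l$. Since $y_\infty$ decays exponentially, a nonzero solution is asymptotic at each end to a nonzero multiple of $e^{lt}$ or $e^{-lt}$ (of $1$ or $t$, if $l=0$).

If $l<\delta$, either alternative forces $f_l=0$. If $l\ge3$, the growth bound forces $f_l$ to decay at both ends. Then $f_l=0$ by the maximum principle, since $l^2>6\ge6y_\infty$. This covers every mode, because $l=1,2$ are absent in the symmetric case. So $f=0$, a contradiction. ∎

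### 5.5. Persistence

**Proposition 6.** *For large $N$ and every $(\tau,\mu)\in\Pi_N$, the map $\mathcal F$ has a zero $\xi$, depending continuously on $(\tau,\mu)$, with $\|\xi\|_2\le C\tau$.*

*Proof.* Put $\varepsilon=\min(1,\tau e^{2\rho})$. By Lemma 2(a), on each half-tube,
$$\mathbf c-\mathbf c_0=O(\varepsilon),\qquad y_0/y-1=O(\varepsilon),\qquad Ju/y_0=O(e^{-\rho}).\tag{12}$$
The same bounds hold for derivatives. So the pointwise estimates below also hold in local Hölder norms.

*The error.* We claim that $\mathcal F(0)=\mathcal E'+\mathcal E''$, where $\mathcal E'$ is symmetric and
$$\|\mathcal E'\|_2\le C\tau,\qquad\|\mathcal E'\|_{9/4}\le C\tau^{3/4},\qquad\|\mathcal E''\|_{9/4}\le C\tau.\tag{13}$$
The midcircle components of $\mathcal F(0)$ vanish. Within unit distance of the cores, the error is $O(\tau)$ by smooth dependence on the parameters. Within distance $3$ of $\gamma_j$, it is $O(e^{-3\ell_j})$. Using cutoffs in $t$, we put both contributions into $\mathcal E''$.

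Elsewhere, since $T$ is special,
$$u_{tt}+u_{ss}+6y_0u+y_0Q(\mathbf c_0,Ju/y_0)=0.$$
Subtract this from (9). Let $\mathbf c'$ be $\mathbf c$ with the entry $\mu/y$ replaced by zero. Then
$$\Lambda\theta_u=6(y-y_0)u+\big[yQ(\mathbf c',Ju/y)-y_0Q(\mathbf c_0,Ju/y_0)\big]+O\big(|\mu|e^{-3\rho}+|\mu|y^{-2}e^{-6\rho}\big).$$
We have $y^{-2}\le C\tau^{-1/8}e^{15\rho/4}$. So the last term is $O(\tau e^{-9\rho/4})$, and goes into $\mathcal E''$.

The first two terms are symmetric and form $\mathcal E'$. By Lemma 2(a), (12) and the quadratic vanishing of $Q$, they are bounded by
$$C\min(1,\tau^2e^{2\rho})e^{-3\rho}+C\varepsilon e^{-4\rho}\le C\min\big(\tau e^{-2\rho},\ \tau^{3/4}e^{-9\rho/4}\big).$$
This proves (13).

*The derivative.* In the operator norm for $\delta=9/4$,
$$\|\mathcal F'(\xi)-\mathcal L\|\le C(\tau^{1/2}+\|\xi\|_{9/4}).\tag{14}$$
On the cores this follows from smooth dependence. On the tubes, $\mathcal F$ does not depend on $a$ or $\lambda$. There (9) and (12) show that the coefficients differ by
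$$O\big(|\mu|+\varepsilon e^{-\rho}+|Jf|/y\big),$$
and $\varepsilon e^{-\rho}\le\tau^{1/2}$. On the midcircles, $X_f$ is a smooth function of $(f,\partial f/y)$, so $\Phi_j''=O(\tau^{-2})$. The contribution to (14) is therefore $O(|\mu|+\tau^{-3}e^{-9\ell_j/4}\|\xi\|_{9/4})$. This suffices because $\ell_j\ge c/\tau$.

*The solution.* By Lemma 5, (13) and (14), the map $\xi\mapsto\xi-\mathcal L^{-1}\mathcal F(\xi)$ is a contraction of a ball of fixed small radius. Its fixed point satisfies $\|\xi\|_{9/4}\le C\tau^{3/4}$. Using (14) again,
$$\|\mathcal L\xi+\mathcal E'+\mathcal E''\|_{9/4}\le C\tau^{5/4}.$$
Apply the symmetric estimate of Lemma 5 to $\mathcal E'$, and the general estimate to the other terms. Since $\|\cdot\|_2\le\|\cdot\|_{9/4}$, we obtain $\|\xi\|_2\le C\tau$.

For fixed $N$, identify the surfaces $M$ for nearby parameters by stretching the tubes. The contractions then depend continuously on $(\tau,\mu)$, and so do their fixed points. ∎

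The equation $\theta_{u+f}=\psi_\lambda$ is elliptic, so $f$ is smooth.

## 6. Removing the obstructions and closing up

**Lemma 7.** *For the solution of Proposition 6, every $\lambda_j$ vanishes and every $a_j$ is diagonal.*

*Proof.* Fix a block and drop the index $j$. Moving a surface by $G\in SU(3)$ commuting with $R$ changes its flux matrix from $F$ to $GFG^{-1}$. The matrix (8) is diagonal, so it commutes with $Z$ and $e^{i\beta}$. The midcircle conditions and (5) therefore give
$$\operatorname{tr}\big((e^{ia}Fe^{-ia}-F)b\big)=\pm3\int h_b\sin\psi_\lambda\;d\mathrm{vol}\qquad(b\in\mathfrak g).$$
The integrand is supported in the core, which is $O(\tau)$-close to $T$ in $C^1$.

Put $K=i[a,F]\in\mathfrak g$. Its entries are imaginary, so it is orthogonal to $\mathfrak p$. Also
$$e^{ia}Fe^{-ia}-F=K+O(|a||K|).$$
Taking $b=\lambda$ gives $c|\lambda|^2\le C|a||K||\lambda|$. Taking $b=K$ gives $|K|\le C|\lambda|$. Since $a=O(\tau)$, both $\lambda$ and $K$ vanish. Finally $F_{11}\ne F_{22}$, so $a$ is diagonal. ∎

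Every block is now special Legendrian. Move the $j$-th block by
$$Z^{-j}e^{i(a_1+\dots+a_j)}e^{-ia_j}e^{in_j\beta},$$
where $a_{j+m}=a_j$. Consecutive blocks then fit together, and the $j$-th tube is the graph of $u+f$ over $Z^{-j}e^{i(a_1+\dots+a_j)}X$. The chain closes up to an immersion of $M$ if
$$Z^{-m}\exp i\Big(N\beta+\sum_{j=1}^ma_j\Big)=I.$$
By (10) and $N\equiv1\pmod4$, it suffices to find a zero of
$$\Psi(\tau,\mu)=N(\beta-\beta^0)+\sum_{j=1}^ma_j-V.$$
This is a continuous map from $\Pi_N$ to the vectors with zero sum. By Lemma 2(c),
$$\Psi_1=|V_1|-N\tau\log(1/\tau)+o(1).$$
So $\Psi_1$ has opposite signs on the two sides of $\Pi_N$ where $\tau$ is constant. On the sides $\mu=\pm\tau^{7/4}$, the function $\Psi_3-\Psi_2$ has the sign of $\mu$, because $N\tau^{3/4}\to\infty$. The Poincaré–Miranda theorem gives a zero of $\Psi$.

Fix such a zero for each large admissible $N$. We obtain a special Legendrian immersion of the genus $g$ surface $M$, with
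$$\beta=\beta^0+V/N+O(\tau/N),\qquad\tau\log\tau=V_1/N+O(\tau).\tag{15}$$

## 7. Embeddedness

### 7.1. Position estimates

Divide $M$ into *pieces* $|t-nP|\le P/2$, indexed by $n$ modulo $N$. The piece $n_j$ includes the $j$-th core. Put $\iota_n=1$ for these pieces, and $\iota_n=0$ for the others. By (15) and Proposition 6:

> $(*)$ A point of piece $n$ at bounded distance in $M$ from its equator or core is mapped to within $O(\tau)$ of $\Sigma_n$.

Piece $n$ has two *tube sheets* $(n,\sigma)$, for $\sigma=\pm1$, given by $t_0\le\sigma(t-nP)\le P/2$. Assign to such a sheet the *frame* $G=D_n$, except that the sheet $(n_j,-1)$ gets the frame $G=D_{n_j}Z$. A point $w$ of the sheet then satisfies
$$r\asymp e^{-|t-nP|}\ge c\sqrt\tau,\tag{16}$$
$$c\,\iota_nr^2-C\tau/r\le|\operatorname{Im}G^{-1}w|\le C(\iota_nr^2+\tau/r),\tag{17}$$
$$\arg\big(\sigma(G^{-1}w)_1\big)=\sigma\tau\log r+O(\tau+\iota_nr^3).\tag{18}$$

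To check these, put $r_0=e^{-|t-nP|}$. By (15), the sheet is the graph of $u+f$ over $GX(t-nP,s)$, up to a diagonal motion of size $O(\tau)$. By Lemma 2(b), $X-X^0$ and its first derivatives are $O(\tau/r_0)$. Also $dX=O(r_0)$, and the first component of $dX$ is $O(r_0^2)$.

- If $\iota_n=0$, then $\rho\ge P/2$. So $u+f$ and its first derivatives are $O(\tau^{3/2})$, and the graph displaces points by $O(\tau)$.
- If $\iota_n=1$, then $u=O(r_0^3)$ and $f=O(\tau r_0^2)$, with derivatives. By (12), the coordinate components of $U$ are $O(r_0)$, and differ from those for $T$ by $O(\tau/r_0)$.

In both cases the graph displaces points by $O(r_0^2)$, which gives (16). In both cases $w$ lies within $O(\tau/r_0)$ of the point of $\Sigma_n$ with the same coordinates. With Lemma 1(a), this gives (17). Finally, the graph changes the first coordinate by $O(|u+f|+|\partial(u+f)|)$. With Lemma 2(b), this gives (18).

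A fixed small neighbourhood of the free point in the $j$-th core is called a *free sheet*. Its frame is $G=D_{n_j}Z^2$, and on it
$$|\operatorname{Im}G^{-1}w|\le C(r^2+\tau),\qquad(G^{-1}w)_1=1+O(r^2+\tau).\tag{19}$$

### 7.2. Excluding double points

Suppose that, for infinitely many admissible $N$, two distinct points $p,p'\in M$ have the same image $w$. We pass to subsequences freely.

**Step 1: the distance from $p$ to $p'$ in $M$ tends to infinity.**

It suffices to show that, on balls of fixed radius about $p$, the suitably normalised immersion converges in $C^1$ to an embedding.

If $p$ stays at bounded distance from a core or an equator, the limit parametrises part of a torus or a sphere.

Otherwise $y(p)\to0$. Then $\mu$, the function $u+f$, and its first two derivatives are all $o(y)$. Apply a diagonal rotation making $\omega_1>0$ and $\arg\omega_2=\arg\omega_3$ at $p$. Then translate, and dilate by $y(p)^{-1/2}$. The limit is
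$$(t,s)\mapsto z(t)\,(0,\cos s,\sin s),\qquad\dot z=-\bar z,\quad z\not\equiv0.$$
So $z=c_1e^{-t}+ic_2e^t$, with real $c_1,c_2$ not both zero. This map is an embedding, because its real part or its imaginary part is one.

**Step 2: reduction to the axis.**

Suppose both points stay at bounded distance from equators or cores. By Step 1 they lie in different pieces. Then $(*)$ and Lemma 4 give $c/N\le C\tau$, contradicting $N\tau\to0$.

Hence $r\to0$. One point lies on a tube sheet, and the other on a tube sheet or a free sheet. Let $n,n'$ be their pieces and $G,G'$ their frames. Both $G^{-1}w$ and $G'^{-1}w$ tend to $\pm e_1$. So
$$G^{-1}G'\to\operatorname{diag}(\pm1,\ e^{i\vartheta},\ \pm e^{-i\vartheta})$$
for some $\vartheta$.

**Step 3: the case $e^{i\vartheta}\ne\pm1$.**

In the second and third coordinates, the real lines of the two frames are uniformly transverse. So (17) and (19) give $r\le C(r^2+\tau/r)$. With (16), this gives $r^2\asymp\tau$.

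Each of our points that lies on a tube sheet is therefore at bounded distance from a waist. By (15) and (18), near the waist $t=(q+\frac12)P$,
$$w_1=(D_q)_{11}\,e^{iV_1/(2N)}+O(\tau).$$
On the $j$-th free sheet, (19) gives
$$w_1=\zeta^2(D_{n_j})_{11}+O(\tau).$$
These leading terms are $12N$-th roots of unity. Since $N\tau\to0$, the leading terms for $p$ and $p'$ must be equal.

The sixth power of the waist term is $\exp(-i\pi k(2q+1)/N)$, which determines $q$ modulo $N$. So two points on tube sheets would be near the same waist, contrary to Step 1.

It remains to compare the $j$-th free sheet with the waist $t=(n_j+q+\frac12)P$, where $0\le q<N$. Let $l$ be the number of bead indices in $(n_j,n_j+q]$. Equality of the leading terms reads
$$e^{i\pi l/3}\,(-1)^q\exp\Big(-\frac{i\pi k(2q+1)}{6N}\Big)=\zeta^2.\tag{20}$$
Taking sixth powers shows that $2N$ divides $k(2q+1)$. Thus $2q+1=N$ and $k$ is even. It follows that $q$ is even and $m$ is odd. Since $|x_j-j/m|<1/(8m)$ for all $j$, we have $l=(m-1)/2$. The left side of (20) is then
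$$\exp\Big(\frac{i\pi}3\Big(\frac{m-1}2-\frac{m+9}2\Big)\Big)=e^{-5\pi i/3}=-\zeta^2,$$
a contradiction.

**Step 4: the case $e^{i\vartheta}=\pm1$.**

Choose representatives so that $q=n'-n$ satisfies $|q|\le N/2$. The ratio of the second diagonal entry of $G^{-1}G'$ to the first is $(-i)^qe^{i\pi q/(2N)}$. It tends to $\pm1$. Hence $q$ is even and $q/N\to0$.

In particular, at most one bead index lies between $n$ and $n'$, endpoints included. Therefore
$$G^{-1}G'=Z^lB^qe^{iqV/N},\qquad|l|\le2,$$
and $l=0$ exactly when both sheets are tube sheets with no core between them. The first diagonal entry tends to $e^{-i\pi l/3}$, which must be $\pm1$. So $l=0$, and that entry tends to $1$.

By (18), the two sheets have the same sign $\sigma$. By (16) and Step 1, $q\ne0$. Subtracting the two instances of (18) gives
$$|q|/N\le C\big(\tau+(\iota_n+\iota_{n'})r^3\big).\tag{21}$$
At most one of $\iota_n,\iota_{n'}$ equals $1$. Suppose, say, that $\iota_n=1$. Since $B^q$ is real, (17) and (21) give
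$$cr^2-C\tau/r\le|\operatorname{Im}G^{-1}w|\le|\operatorname{Im}G'^{-1}w|+C|q|/N\le C(\tau/r+r^3).$$
As $r\to0$, this forces $r^3\le C\tau$.

So in every case (21) yields $1/N\le C\tau$, contradicting $N\tau\to0$.

### 7.3. Conclusion

For all large admissible $N$, the special Legendrian immersion of the closed genus $g$ surface $M$ is injective, hence an embedding. Each of its $N-m$ spherical pieces contains a region $C^1$-close to a fixed equatorial band of the unit sphere. Its area is therefore at least $c(N-m)$, which tends to infinity with $N$. This proves the Theorem. ∎
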